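\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{re}[thm]{Remark}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}

\begin{document}

\title[A criterion for $W^{2,p}$ estimates]{A Necessary and Sufficient Condition for $W^{2,p}$ Estimates on Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $1<p<\infty$, we characterize the bounded Lipschitz domains on which the Dirichlet problem for a nondivergence form elliptic equation with VMO coefficients is solvable in $W^{2,p}$. The criterion is a weighted Hardy inequality, or equivalently a testing condition on cubes. It involves only the flatness numbers of the boundary and one positive solution, and it contains no smallness assumption. The same criterion is proved for convex fully nonlinear equations when $p$ exceeds Escauriaza's exponent.
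\end{abstract}

\maketitle

\section{Introduction}

This paper determines the Lipschitz domains on which nondivergence form elliptic equations have $W^{2,p}$ regularity up to the boundary. Li, Li and Zhang \cite{LLZ} proved $W^{2,p}$ estimates on $C^{1,\alpha}$ domains with $\alpha>1-1/p$. We replace this hypothesis by one that is both necessary and sufficient. Fully nonlinear equations are treated in Section 5.

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz domain and $d(x)=\dist(x,\pO)$. Let $L=a^{ij}D_{ij}$, where $(a^{ij})\in VMO(\mathbb R^n)$ is symmetric with eigenvalues in $[\lambda,\Lambda]$, $\lambda>0$. This includes elliptic coefficients that are continuous on $\bar\Omega$. The criterion has two ingredients.

The first is geometric. Fix $0<\kappa<1/4$ such that $\Omega\cap B_r(z)$ contains a ball of radius $2\kappa r$ whenever $z\in\bar\Omega$ and $0<r\le2\diam\Omega$. Put
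$$
\beta(x,r)=\inf_{\Pi}\frac1{r^{n}}\int_{\pO\cap B_r(x)}\dist(y,\Pi)\,d\sigma(y),\qquad \beta(x)=\beta\big(x,2d(x)/\kappa\big),
$$
where $\Pi$ runs over hyperplanes and $\sigma$ is surface measure. The second is one positive solution. Fix a ball $B^*\subset\subset\Omega$ and let $G\in W^{2,n}_{loc}(\Omega)\cap C(\bar\Omega)$ solve $LG=-\chi_{B^*}$ with $G=0$ on $\pO$. Set
$$
h=\frac Gd,\qquad w=\frac{\beta G}{d^2},\qquad d\mu=w^p\chi_\Omega\,dx .
$$
For a cube $R$, let $\cF(R)$ be the family of its dyadic subcubes, $R$ included, whose closures meet $\pO$. For such a cube $Q$, with diameter $d_Q$, put
$$m_Q=d_Q^{\,n-2p}\sup_{\Omega\cap2Q}G^p.$$

\begin{thm}\label{t1}
Let $1<p<\infty$. The following are equivalent.

$(i)$ For every $f\in L^p(\Omega)$ there is $u\in W^{2,p}(\Omega)\cap W^{1,p}_0(\Omega)$ with $Lu=f$.

$(ii)$ There is $C$ such that, for every Lipschitz function $\phi$,
\begin{equation}\label{hardy}
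\|w\phi\|_{L^p(\Omega)}\le C\big(\|hD\phi\|_{L^p(\Omega)}+\|G\phi\|_{L^p(\Omega)}\big).
\end{equation}

$(iii)$ $\mu(\Omega)<\infty$, and there is $C$ such that, for every cube $R$ with $d_R\le\diam\Omega$,
\begin{equation}\label{test}
\sum_{Q\in\cF(R)}\Big(\frac{\mu(Q)}{m_Q}\Big)^{\frac1{p-1}}\mu(Q)\le C\mu(R).
\end{equation}

In this case $u$ is unique and $\|u\|_{W^{2,p}(\Omega)}\le C\|f\|_{L^p(\Omega)}$.
\end{thm}

We call $p$ \emph{admissible} when these statements hold. A simpler condition determines the admissible exponents up to one endpoint, and determines them exactly when $p>n$.

\begin{thm}\label{t2}
Consider the condition
\begin{equation}\label{ball}
\Big(\frac1{r^n}\int_{\Omega\cap B_r(z)}w^p\,dx\Big)^{1/p}\le\frac C{r^2}\sup_{\Omega\cap B_r(z)}G\qquad\text{for all } z\in\pO,\ 0<r\le2\diam\Omega .
\end{equation}

$(i)$ If $p$ is admissible, then \eqref{ball} holds.

$(ii)$ If \eqref{ball} holds, then every exponent in $(1,p)$ is admissible.

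$(iii)$ If \eqref{ball} holds and $p>n$, then $p$ is admissible.
\end{thm}

On smoother domains the operator drops out of the criterion.

\begin{cor}\label{c3}
$(i)$ If $\Omega$ is $C^{1,Dini}$, then $p$ is admissible if and only if $\|\beta\phi/d\|_{L^p(\Omega)}\le C\|\phi\|_{W^{1,p}(\Omega)}$ for all Lipschitz $\phi$.

$(ii)$ If $\Omega$ is $C^1$ and its normal has a modulus of continuity $\omega$ with $\int_0^1(\omega(t)/t)^p\,dt<\infty$, then $p$ is admissible.

$(iii)$ If $\Omega$ is $C^1$ and $p>n$, then $p$ is admissible if and only if $\pO$ is of class $W^{2-1/p,p}$.
\end{cor}

\begin{re}
$(i)$ Let $p$ be admissible, let $b^i,c$ be bounded, and let $u,g\in W^{2,p}(\Omega)$ satisfy $Lu+b^iD_iu+cu=f$, with $u=g$ on a relatively open set $T\subset\pO$. Apply Theorem \ref{t1} to cutoffs of $u-g$ and interpolate as in \cite[Theorem 9.11]{GT}. This gives
$$\|u\|_{W^{2,p}(\Omega')}\le C\big(\|u\|_{L^p(\Omega)}+\|f\|_{L^p(\Omega)}+\|g\|_{W^{2,p}(\Omega)}\big),\qquad \Omega'\subset\subset\Omega\cup T.$$
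So Corollary \ref{c3}$(ii)$, used in small subdomains, contains \cite[Theorem 1.1]{LLZ}.

$(ii)$ The function $G$ cannot be omitted. For the Laplacian on a polygon, $w\le C|x|^{\pi/\vartheta-2}$ near a vertex $0$ of opening $\vartheta\ne\pi$, and the reverse bound holds on a subsector. Theorem \ref{t2} then gives the classical condition $\pi/\vartheta>2-2/p$ of \cite{Gr}, whereas $\beta$ behaves alike at convex and reentrant corners.

$(iii)$ What is characterized is solvability with an estimate. An a priori inequality for functions already known to lie in $W^{2,p}$ is a weaker property. Non-Lipschitz domains are not considered here.
\end{re}

On $C^{1,1}$ domains the $W^{2,p}$ theory is classical \cite{GT}. It was extended to VMO coefficients in \cite{CFL1,CFL2}, and to fully nonlinear equations in \cite{C,E,W}. Some restriction on the domain is needed, since Jerison and Kenig \cite{JK} found a $C^1$ domain on which even $W^{2,1}$ regularity fails for smooth $f$. For the Laplacian on a convex domain, every $p\le2$ is admissible \cite{A,Fr}.

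The closest earlier work is that of Maz'ya and Shaposhnikova \cite[Chapter 14]{MS}; see \cite{BG} for a recent account and extensions. Their sufficient condition is that the boundary charts have small norm in a space of Sobolev multipliers, which for $p>n$ amounts to $\pO\in W^{2-1/p,p}$. They also prove that $W^{2-1/p,p}$ is necessary under an additional regularity assumption on the normal. For linear equations with continuous coefficients, the sufficiency statements in Corollary \ref{c3}$(ii)$ and $(iii)$ are therefore due to them. Their condition excludes convex polygons, so it is not necessary. Inequality \eqref{hardy} is a multiplier condition in which the weight $h$ takes the place of smallness. To our knowledge, no necessary and sufficient condition on general Lipschitz domains was available, even for the Laplacian. For nonlinear equations on $C^{1,\alpha}$ domains, the estimates in \cite{LLZ} lose integrability; see also \cite{DL} for $W^{2,\delta}$ estimates.

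The idea of the proof is as follows. As in \cite{LLZ}, we apply interior estimates at the Whitney scale after subtracting an affine function. We do not fix a H\"older rate for the affine approximation. Instead we show that the error created at scale $r$ is controlled by $r^2f$ and $\beta u$. This leads, roughly, to
$$\|D^2u\|_{L^p}\approx\|f\|_{L^p}+\|\beta u/d^2\|_{L^p}.$$
By the boundary Harnack principle, $u/G$ behaves like a positive potential $\cI f$. The problem thus becomes a two-weight inequality for $\cI$.

Several tools are borrowed. The numbers $\beta$ go back to Dorronsoro \cite{Do} and Jones \cite{Jo}, and they govern the Sobolev regularity of planar quasiconformal maps in \cite{APS}. Conditions of the form \eqref{test} come from \cite{KS,ARS}, and Prats and Tolsa \cite{PT} used them for singular integrals on Sobolev spaces of domains. Lemma \ref{major} adapts the iteration of Kilpel\"ainen and Mal\'y \cite{KM}, Lemma \ref{decay} follows Caffarelli's approximation scheme \cite{C}, and Theorem \ref{t2}$(ii)$ is a bump argument as in \cite{Pe}.

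Section 2 contains the geometric lemmas and Section 3 the comparison estimates. The results above are proved in Section 4, and their nonlinear counterparts in Section 5.

\medskip
\noindent\textbf{Notation.}\\
1. $\Omega_r(x)=\Omega\cap B_r(x)$, $(\pO)_r(x)=\pO\cap B_r(x)$ and $G_r(x)=\sup_{\Omega_r(x)}G$.\\
2. $[f]_{t;x,r}=\big(r^{-n}\int_{\Omega_r(x)}|f|^t\big)^{1/t}$, $[f]_{x,r}=[f]_{1;x,r}$ and $\|f\|_t=\|f\|_{L^t(\Omega)}$.\\
3. $M$ is the Hardy--Littlewood maximal operator and $M_tf=(M|f|^t)^{1/t}$. Functions on $\Omega$ are extended by zero unless stated otherwise.\\
4. $A(z,r)$ is a ball of radius $\kappa r$ whose double lies in $\Omega_r(z)$.\\
5. Cubes are half open, with sides parallel to the axes. Also $r_j=2^{-j}$ and $p'=p/(p-1)$.\\
6. Constants may depend on $n$, the exponents, the operator, $\Omega$, $\kappa$, $B^*$ and the constant in the hypothesis being used.

\section{Flatness numbers and boundary cubes}

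By scaling, we assume from now on that $\diam\Omega=1/2$. For $z\in\pO$, $x\in\bar\Omega$, $0<r\le1$ and $s,t>0$,
\begin{equation}\label{adr}
cr^{n-1}\le\sigma((\pO)_r(z))\le Cr^{n-1},\qquad|\Omega_s(x)\cap\{d\le t\}|\le Cs^{n-1}t .
\end{equation}
In particular $\beta\le C$. If $x\in A(z,r)$, then $\kappa r\le d(x)\le r$ and $B_r(z)\subset B_{2d(x)/\kappa}(x)$. Hence
\begin{equation}\label{bb}
\beta(z,r)\le C\inf_{A(z,r)}\beta .
\end{equation}

The layers $\Omega^k=\{r_{k+2}<d\le r_{k+1}\}$, $k\ge0$, partition $\Omega$, and the layers $\Sigma_j=\{\kappa r_j\le d\le r_j\}\subset\Omega$ have bounded overlap. For $\psi\ge0$ put $P_j\psi(x)=r_j^{-n}\int_{\Sigma_j\cap B_{2r_j}(x)}\psi$. Let $0\le j\le k$, let $x\in\Omega^k$, and let $z\in\pO$ be nearest to $x$. Then
\begin{equation}\label{count}
\inf_{A(z,r_j)}\psi\le CP_j\psi(x),\qquad\int_{\Omega^k}P_j\psi\le C2^{j-k}\int_{\Sigma_j}\psi .
\end{equation}
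The second inequality follows from Fubini's theorem and \eqref{adr}.

For $Q\in\cF(R)$, $d_R\le 1/2$, choose $z_Q\in\bar Q\cap\pO$ and put $A_Q=A(z_Q,d_Q)$. For fixed $R$ these balls have bounded overlap, because $x\in A_Q$ forces $d_Q\approx d(x)$ and $\dist(x,Q)\le d_Q$.

Call an affine function $\ell$ a \emph{unit} function if $|D\ell|=1$. Let $\ell_{z,r}$ be a unit function whose zero set attains the infimum in $\beta(z,r)$.

\begin{lemma}\label{geo}
Let $z\in\pO$ and $0<r\le1$.

$(i)$ For unit functions $\ell,\ell'$,
$$\min_\pm\sup_{B_r(z)}|\ell\pm\ell'|\le Cr^{1-n}\int_{(\pO)_r(z)}(|\ell|+|\ell'|)\,d\sigma .$$

$(ii)$ If $i\ge k\ge1$ and $y\in(\pO)_{r_k}(z)$, then $|\ell_{z,r_k}(y)|\le Cr_i+C\sum_{j=k-1}^ir_j\beta(y,r_j)$.

$(iii)$ If $\eta$ is small and $\beta(z,r)\le c\eta^n$, then $\ell=\pm\ell_{z,r}$, with a suitable sign, satisfies
$$B_{r/2}(z)\cap\{\ell>\eta r\}\subset\Omega_{r/2}(z)\subset\{\ell\ge-\eta r\}.$$
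\end{lemma}

\begin{proof}
$(i)$ Write $\delta r=r^{1-n}\int_{(\pO)_r(z)}(|\ell|+|\ell'|)\,d\sigma$ and use graph coordinates at $z$. By Chebyshev's inequality there are $n$ points of $(\pO)_r(z)$ at which $|\ell|+|\ell'|\le C\delta r$, and whose projections lie close to the vertices of a regular simplex of size $cr$ in $\mathbb R^{n-1}$. Along the hyperplane through these points, the tangential gradients of $\ell$ and $\ell'$ are at most $C\delta$. So both $D\ell$ and $D\ell'$ are, up to sign, within $C\delta$ of its unit normal. The claim follows.

$(ii)$ Since $B_{r_k}(z)\subset B_{r_{k-1}}(y)$, part $(i)$ gives $|\ell_{z,r_k}(y)|\le|\ell_{y,r_{k-1}}(y)|+Cr_{k-1}\beta(y,r_{k-1})$. Likewise $|\ell_{y,r_j}(y)|\le|\ell_{y,r_{j+1}}(y)|+Cr_j\beta(y,r_j)$. Finally, $|\ell_{y,r_i}(y)|\le Cr_i$.

$(iii)$ If $|\ell(y)|\ge\eta r$ at some $y\in(\pO)_{r/2}(z)$, then $|\ell|\ge\eta r/2$ on $B_{\eta r/2}(y)$, and \eqref{adr} gives $\beta(z,r)\ge c'\eta^n$. So for $c<c'$ the two convex sets $B_{r/2}(z)\cap\{\pm\ell>\eta r\}$ miss $\pO$. Both $\Omega$ and its complement contain a ball of radius comparable to $r$ inside $B_{r/2}(z)$. For small $\eta$, one of the two sets therefore lies in $\Omega$ and the other in its complement.
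\end{proof}

\begin{lemma}\label{rellich}
If $1<p<\infty$ and $u\in W^{2,p}(\Omega)\cap W^{1,p}_0(\Omega)$, then $\|\beta u/d^2\|_p\le C\|u\|_{W^{2,p}(\Omega)}$.
\end{lemma}

\begin{proof}
Extend $u$ boundedly to $W^{2,p}(\mathbb R^n)$. Fix a Lebesgue point $x\in\Omega$ of $u$ and $Du$, and put $r=2d(x)/\kappa$ and $m=r^2M(D^2u)(x)$. Let $l$ be the affine function for which $u-l$ and its gradient have mean zero on $B_{2r}(x)$. Poincar\'e's inequality, telescoped over the balls $B_{2^{-j}r}(x)$, gives
$$|u(x)-l(x)|+r^{-n}\int_{B_{2r}(x)}\big(|u-l|+r|D(u-l)|\big)\le Cm.$$
Since $u$ has zero trace, the $W^{1,1}$ trace inequality yields $\int_{(\pO)_r(x)}|l|\,d\sigma\le Cr^{n-1}m$. Hence $r|Dl|\beta(x)\le Cm$. It also follows that $|l|\le Cm$ at some point of $B_r(x)$, so $|u(x)|\le Cm+r|Dl|$. Thus $\beta(x)|u(x)|\le Cm$, and the maximal theorem completes the proof.
\end{proof}

\section{Preliminary results}

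We use a setting that also covers Section 5. Let $F(X,x)$ and $S(X,x)$ be uniformly elliptic with constants $\lambda,\Lambda$ and measurable in $x\in\mathbb R^n$. Assume that $F(0,x)=0$, that $S$ is convex and positively homogeneous of degree one in $X$, and that
\begin{equation}\label{FS}
F(X+Y,x)-F(X,x)\le S(Y,x).
\end{equation}
Write $F[u]=F(D^2u,x)$. For Theorem \ref{t1} one takes $F=S=L$. Unless stated otherwise, solutions, subsolutions and supersolutions lie in $W^{2,n}_{loc}$ and are continuous up to the boundary, so the comparison principle applies. We assume that the following hold for some $q\in(1,p)$ and $\alpha\in(1-1/p,1)$.

\smallskip
(H1) On bounded Lipschitz domains, the Dirichlet problems for $F$ and $S$ with bounded right-hand side and continuous boundary values are solvable. The solutions lie in $W^{2,t}_{loc}$ for all $t<\infty$.

(H2) If $B$ is a ball of radius $r\le1$, $\psi\ge0$ is bounded, $S[V]=-\psi$ in $B$ and $V=0$ on $\partial B$, then $\|V\|_{L^q(B)}\le Cr^2\|\psi\|_{L^q(B)}$. We call $V\ge0$ the \emph{potential} of $\psi$ in $B$.

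(H3) If $F[u]=f\in L^\infty$ in $B_r(x)\subset\Omega$, then $[D^2u]_{p;x,r/2}\le C\big(r^{-2}[u]_{x,r}+[f]_{p;x,r}\big)$.

(H4) Let $\ell$ be a unit function, $\ell(z)=0$, $r\le1$ and $U=B_r(z)\cap\{\ell>0\}$. If $F[H]=0$ in $U$ and $H=0$ on the flat part of $\partial U$, then for some number $a$,
$$|a|\le Cr^{-1}\sup_U|H|,\qquad|H(x)-a\ell(x)|\le C\big(|x-z|/r\big)^{1+\alpha}\sup_U|H|\quad\text{in }U.$$

For $F=S=L$ these hold for all $q>1$ and $\alpha<1$. They are standard consequences of the interior and boundary $W^{2,t}$ estimates, $1<t<\infty$, and the solvability theorem on smooth domains in \cite{CFL1,CFL2}. For (H1) one mollifies the coefficients and uses the Krylov--Safonov estimates up to the boundary. The $L^1$ average in (H3) comes from the local maximum principle, and (H4) from the embedding $W^{2,t}\subset C^{1,\alpha}$ for large $t$.

From now on $G$ solves $S[G]=-\chi_{B^*}$ with $G=0$ on $\pO$, and $h,w,\mu,m_Q$ are defined from this $G$. We use three elementary facts.
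\begin{itemize}
\item $S$ is subadditive.
\item $F[u]=f$ implies $S[\pm u]\ge-|f|$.
\item For each $v$ there is a linear operator $L'\le S$, with measurable coefficients and ellipticity constants $\lambda,\Lambda$, such that $L'v=S[v]$. We call it a \emph{linearization at $v$}.
\end{itemize}

The next lemma is the boundary Harnack principle in the form that we need.

\begin{lemma}\label{bhp}
There are $\rho_0>0$, $C$ and a power $N\geq 2$ of $2$ with the following property. Let $z\in\pO$, $Nr\le\rho_0$, and let $L'$ be linear with measurable coefficients and ellipticity constants $\lambda,\Lambda$. Suppose that $L'v_1\ge0\ge L'v_2$ and $v_2\ge0$ in $\Omega_{Nr}(z)$, and that $v_1\le0$ on $(\pO)_{Nr}(z)$. Then
$$v_1\inf_{A(z,r)}v_2\le Cv_2\sup_{\Omega_{Nr}(z)}v_1^+\quad\text{in }\Omega_r(z).$$
\end{lemma}

\begin{proof}
Take a graph cylinder $U\subset\Omega_{Nr/2}(z)$ based at $z$, such that the cylinder $U'$ of half its size contains $\Omega_r(z)$. Let $x^*$ be the center of $U$. Mollify the coefficients of $L'$, and let $v_1^\epsilon,v_2^\epsilon$ solve the resulting homogeneous equation in $U$ with boundary values $v_1^+,v_2$. Then $v_1\le v_1^\epsilon+o(1)$ and $v_2^\epsilon\le v_2+o(1)$ as $\epsilon\to0$. This is \cite[Lemma 2.2]{Sa}, whose proof by the Aleksandrov estimate needs only $D^2v_i\in L^n_{loc}$.

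By the weak Harnack inequality, $v_2\ge c\inf_{A(z,r)}v_2$ on the top of $U$. Hence $v_2^\epsilon(x^*)\ge c\inf_{A(z,r)}v_2$ by \cite[Lemma 2.3]{Sa}. Also $v_1^\epsilon(x^*)\le\sup v_1^+$. Bauman's theorem \cite{Ba}, in the form \cite[Corollary 2.7]{Sa}, states that $v_1^\epsilon/v_2^\epsilon\le Cv_1^\epsilon(x^*)/v_2^\epsilon(x^*)$ in $U'$, with $C$ independent of $\epsilon$. Let $\epsilon\to0$.
\end{proof}

We take $\rho_0<\dist(B^*,\pO)$, and write $h_j(z)=G_{r_j}(z)/r_j$.

\begin{lemma}\label{G}
Let $z\in\pO$ and $0<r\le1$.

$(i)$ If $x\in\bar\Omega$, $y\in\Omega$, $|x-y|\le Kr$ and $d(y)\ge r/K$, then $G_r(x)\le C_KG(y)$. In particular $G_{2r}(x)\le CG_r(x)$, and
\begin{equation}\label{bw}
\beta(z,r)\,r^{-2}G_r(z)\le C\inf_{A(z,r)}w .
\end{equation}

$(ii)$ There is $\gamma\in(0,1)$ such that $G\le C(d/r)^\gamma G_r(z)$ in $\Omega_r(z)$.

$(iii)$ If $S[v]\ge0$ in $\Omega_r(z)$ and $v\le0$ on $(\pO)_r(z)$, then $v\le C[v^+]_{z,r}\,G/G_r(z)$ in $\Omega_{r/2}(z)$.

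$(iv)$ For each $\epsilon>0$ there are $\beta_0>0$ and $C$ such that, if $0\le i\le k$ and $\beta(z,r_j)\le\beta_0$ for all $i<j<k$, then
$$C^{-1}2^{-\epsilon(k-i)}\le h_k(z)/h_i(z)\le C2^{\epsilon(k-i)}.$$
\end{lemma}

\begin{proof}
The function $G$ is positive and continuous in $\Omega$, and near $\pO$ it solves a homogeneous linear equation. So $(i)$ follows from the Harnack inequality, the Carleson estimate \cite[Section 2, Step 2]{DS} and \eqref{bb}. Part $(ii)$ is the boundary H\"older estimate \cite[Section 9.9]{GT}.

For $(iii)$, let $L'$ be a linearization at $v$, so that $L'v\ge0\ge L'G$. The local maximum principle \cite[Theorem 9.26]{GT} gives $v\le C[v^+]_{z,r}$ in $\Omega_{3r/4}(z)$. Where $d\ge cr$, the claim follows from $(i)$. At any other point, apply Lemma \ref{bhp} to $v$ and $G$ at the nearest boundary point, with radius $cr$, and use $(i)$.

For $(iv)$, let $\theta=2^{-\nu}$ be small, $r\le\rho_0$ and $\beta(z,r)\le c\theta^n$. By Lemma \ref{geo}$(iii)$, the balls $B^\pm$ of radius $r/8$ centered at $z\pm(\frac18+3\theta)rD\ell$ satisfy $B^+\subset\Omega$ and $B^-\cap\Omega=\emptyset$. Radial barriers and $(i)$ give
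\begin{align*}
G&\ge cr^{-1}G_r(z)\dist(\cdot,\partial B^+)\quad\text{in }B^+,\\
G&\le Cr^{-1}G_r(z)\dist(\cdot,B^-)\quad\text{in }\Omega\cap2B^-.
\end{align*}
Together with doubling, this yields $C_0^{-1}\theta\le G_{\theta r}(z)/G_r(z)\le C_0\theta$, with $C_0$ independent of $\theta$. Choose $\nu$ with $C_0\le2^{\epsilon\nu}$, put $\beta_0=c\theta^n$, and iterate. The boundedly many remaining steps are covered by doubling.
\end{proof}

\begin{lemma}\label{lower}
Let $y\in\pO$ and $0\le i\le k$. If $\Psi\geq 0$, $V\ge0$ and $S[V]\le-\Psi$ in $B_{2r_i}(y)$, then
$$\inf_{B_{r_k}(y)}V\ge c\sum_{j=i}^kr_j^2\inf_{A(y,r_j)}\Psi .$$
\end{lemma}

\begin{proof}
The function $V-\inf_{B_{2r_j}(y)}V$ is a nonnegative supersolution in $B_{2r_j}(y)$. By comparison with a paraboloid, it is at least $cr_j^2\inf_{A(y,r_j)}\Psi$ on $\frac12A(y,r_j)$. By the weak Harnack inequality, the same bound holds on $B_{r_j}(y)$ with a smaller $c$. Sum over $j$.
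\end{proof}

Now define
$$T_jf(x)=\frac{r_j^2\,[f]_{x,r_j}}{G_{r_j}(x)}\quad(x\in\bar\Omega),\qquad\cI f(x)=\sum_{j\ge0,\ r_j\ge d(x)}T_jf(x)\quad(x\in\Omega).$$
The term $T_0f$ is a constant multiple of $\|f\|_1$. By doubling,
\begin{equation}\label{shift}
T_jf(x)\le C\,T_{(j-4)^+}f(y)\qquad\text{if }|x-y|\le8r_j .
\end{equation}

\begin{lemma}\label{major}
Let $F[u]=f\in L^\infty(\Omega)$ and $u=0$ on $\pO$. Then $\|u\|_1\le C\|f\|_q$, and for $z\in\pO$ and $k\ge0$,
$$[u]_{z,r_k}\le CG_{r_k}(z)\inf_{\Omega_{8r_k}(z)}\cI(M_qf).$$
\end{lemma}

\begin{proof}
Let $V_j$ be the potential of $|f|$ in $B_{r_j}(z)$. Since $|u|\le V_0$, the first claim follows from (H2). Define $a_0=0$ and
$$e_j=[(|u|-a_jG)^+]_{z,r_j},\qquad a_{j+1}=a_j+C_0e_j/G_{r_j}(z),$$
where $C_0$ is the constant in Lemma \ref{G}$(iii)$. That lemma, applied to $\pm u-a_jG-V_j$, gives $|u|\le a_{j+1}G+V_j$ in $\Omega_{r_{j+1}}(z)$. By (H2),
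$$e_{j+1}\le Cr_j^2[f]_{q;z,r_j}\le Cr_j^2[M_qf]_{z,r_j}.$$
Also $e_0\le C[M_qf]_{z,1}$. Therefore
$$[u]_{z,r_k}\le e_k+Ca_kG_{r_k}(z)\le CG_{r_k}(z)\sum_{j\le k}T_j(M_qf)(z),$$
and \eqref{shift} completes the proof.
\end{proof}

The last lemma of this section identifies Sobolev solutions with continuous ones.

\begin{lemma}\label{unique}
Let $F=S=L$ and $f\in L^\infty(\Omega)$. If $u\in W^{2,p}(\Omega)\cap W_0^{1,p}(\Omega)$ satisfies $Lu=f$, then $u$ equals the solution $u_f$ with zero boundary values given by {\rm(H1)}.
\end{lemma}

\begin{proof}
The function $v=u-u_f$ solves $Lv=0$, so it lies in $W^{2,t}_{loc}(\Omega)$ for all $t$ by \cite{CFL1}. Extend $u$ to $W^{2,p}(\mathbb R^n)$. For $z\in\pO$ put $b_j=r_j^{-n}\int_{B_{r_j}(z)}|D^2u|$. Apply Poincar\'e's inequality to $u\chi_\Omega$, and then to $Du$ on the balls $B_{r_j}(z)$. This gives
$$[u]_{z,r_k}\le Cr_k^{1-n}\int_{B_{r_k}(z)}|Du|\le Cr_k\Big(\|u\|_{W^{2,p}}+\sum_{j\le k}r_jb_j\Big).$$

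Fix $k>i\ge2$. Let $\Psi=\min\{M(D^2u),K\}$ on $\Omega\cap\{d\le r_i\}$ and $\Psi=0$ elsewhere. Here $K$ is so large that $b_j\le C\inf_{A(z,r_j)}\Psi$ for all $z$ and all $i\le j\le k$. Let $V$ be the potential of $\Psi$ in a unit ball centered on $\pO$. By Lemma \ref{lower},
$$[u]_{z,r_k}\le C_{i,u}\,r_k+C\inf_{B_{r_k}(z)}V.$$

Since $u_f$ vanishes continuously on $\pO$, the local maximum principle gives $|v|\le\epsilon_k+CV$ on $\{d=r_k/2\}$. Here $\epsilon_k\to0$ as $k\to\infty$ with $i$ fixed. By comparison, the same bound holds in $\{d>r_k/2\}$. Using (H2) and letting $k\to\infty$, we get $\|v\|_q\le C\|M(D^2u)\|_{L^q(\Omega\cap\{d\le r_i\})}$. Now let $i\to\infty$.
\end{proof}

\section{$W^{2,p}$ estimates on Lipschitz domains}

We compare two properties:
\begin{align}
\|D^2u\|_p&\le C\|f\|_p\quad\text{whenever }F[u]=f\in L^\infty(\Omega),\ u=0\text{ on }\pO;\tag{W}\label{W}\\
\|w\,\cI f\|_p&\le C\|f\|_p\quad\text{for all }f\in L^p(\Omega).\tag{P}\label{P}
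\end{align}
Since $\|u\|_1\le C\|f\|_q$, property \eqref{W} bounds the full $W^{2,p}$ norm of $u$.

\begin{thm}\label{t4}
Assume \eqref{FS} and {\rm(H1)--(H4)}. Then \eqref{P} implies \eqref{W}. If $F=S$, then \eqref{W} implies \eqref{P}.
\end{thm}

Fix $s\in(q,p)$ and $\alpha_1\in(1-1/p,\alpha)$. For $u$ and $f$ as in \eqref{W}, put
$$E(z,r)=\min_{a\in\mathbb R}\,[u-a\ell_{z,r}]_{z,r},\qquad\Phi=M_qf+M_s\big(w\,\cI(M_qf)\big).$$
The main step is the following estimate, which needs no flatness assumption.

\begin{lemma}\label{decay}
There is $\theta=2^{-\nu}$ such that, for $z\in\pO$ and $r=r_k$ with $k\ge3$,
$$E(z,\theta r)\le\theta^{1+\alpha_1}E(z,r)+Cr^2\inf_{\Omega_r(z)}\Phi .$$
\end{lemma}

\begin{proof}
Write $E=E(z,r)$, $\ell=\ell_{z,r}$, and
$$b=[f]_{q;z,8r}+\frac{[u]_{z,r}}{G_r(z)}\,[w]_{s;z,8r}.$$
By Lemma \ref{major} and \eqref{bw},
\begin{equation}\label{b}
b\le C\inf_{\Omega_r(z)}\Phi,\qquad\beta(z,r)[u]_{z,r}\le Cr^2b .
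\end{equation}
Small constants $\eta\le\theta\le1/64$ will be chosen below. If $\beta(z,r)>c\eta^n$, then $E(z,\theta r)\le\theta^{-n}[u]_{z,r}\le C_{\theta,\eta}r^2b$, and we are done. So assume that the conclusion of Lemma \ref{geo}$(iii)$ holds. Let $a$ attain the minimum in $E$ and put $v=u-a\ell$. Since $E\le[u]_{z,r}$ and $[\ell]_{z,r}\ge cr$, we have $|a|\le C[u]_{z,r}/r$.

\emph{Step 1: a supersolution above the boundary values of $v$.}
Define $t$ by $1/t=1/q-1/s$. Let $\epsilon=1/(2t)$, and take $\beta_0$ from Lemma \ref{G}$(iv)$. For $i>k$ set
$$\Psi=\frac{(r/d)^\epsilon\,w}{h_k(z)}\,\chi_{\Omega\cap\{d\ge\kappa r_i\}}.$$
This function is bounded. By H\"older's inequality and \eqref{adr}, $|a|[\Psi]_{q;z,8r}\le Cb$, uniformly in $i$.

Let $y\in(\pO)_r(z)$, and let $j^*\le\infty$ be the first index $j\ge k-1$ with $\beta(y,r_j)>\beta_0$. For $k-1\le j\le\min\{i,j^*\}$, Lemma \ref{G}$(iv)$ gives $h_k(z)\le C2^{\epsilon(j-k)}h_j(y)$. So, by \eqref{bw},
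$$r_j\beta(y,r_j)\le Cr_j^2\inf_{A(y,r_j)}\Psi .$$
If $j^*<i$, then $\sum_{j>j^*}r_j\beta(y,r_j)\le Cr_{j^*}\le Cr_{j^*}\beta(y,r_{j^*})$. In both cases, Lemma \ref{geo}$(ii)$ yields
$$|\ell(y)|\le C_1r_i+C\sum_{j=k-1}^ir_j^2\inf_{A(y,r_j)}\Psi .$$

Let $V$ be the potential of $|f|+C_2|a|\Psi$ in $B_{8r}(z)$, and put $W=V+C_1|a|r_i$. For a large constant $C_2$, Lemma \ref{lower} and (H2) give
\begin{equation}\label{Wsup}
S[W]\le-|f|,\qquad|v|\le W\ \text{ on }(\pO)_r(z),\qquad[W]_{z,r}\le Cr^2b+C|a|r_i .
\end{equation}

\emph{Step 2: approximation in a half ball.}
In this step, constants are independent of $\theta$ and $\eta$. Since $F[v]=f$, Lemma \ref{G}$(iii)$ applies to $\pm v-W$. Together with Lemma \ref{G}$(ii)$, it gives
\begin{equation}\label{vW}
|v|\le W+C_3(d/r)^\gamma E\quad\text{in }\Omega_{r/2}(z).
\end{equation}
In the strip $\Omega_{r/4}(z)\cap\{\ell\le2\eta r\}$ we have $d\le4\eta r$. Hence $|v|\le W'$ there, where $W'=W+C_3(4\eta)^\gamma E$.

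Let $z'$ be the projection of $z$ onto $\{\ell=2\eta r\}$, and put $U=B_{r/8}(z')\cap\{\ell>2\eta r\}$. Then $|z-z'|\le3\eta r$ and $\bar U\subset\Omega_{r/4}(z)$. Solve
$$F[H]=0\ \text{ in }U,\qquad H=\operatorname{sgn}(v)\,(|v|-W')^+\ \text{ on }\partial U.$$
The boundary values are continuous and vanish on the flat part. By \eqref{vW} they are bounded by $C_3E$. By \eqref{FS}, $S[\pm(v-H)]\ge-|f|$, so comparison gives $|v-H|\le W'$ in $U$.

By (H4) there is $a'$ with $|a'|\le CE/r$ and
$$|H-a'(\ell-2\eta r)|\le C\theta^{1+\alpha}E\quad\text{in }U\cap B_{\theta r}(z).$$
The rest of $\Omega_{\theta r}(z)$ lies in the strip, where $|a'\ell|\le C\eta E$. Altogether,
$$|u-(a+a')\ell|\le W+C(\theta^{1+\alpha}+\eta^\gamma)E\quad\text{in }\Omega_{\theta r}(z).$$

\emph{Step 3: conclusion.}
By Lemma \ref{geo}$(i)$, $|\ell\pm\ell_{z,\theta r}|\le C_\theta r\beta(z,r)$ on $B_{\theta r}(z)$ for one choice of sign. Also $|a+a'|\le C[u]_{z,r}/r$. Average over $\Omega_{\theta r}(z)$, use \eqref{b} and \eqref{Wsup}, and let $i\to\infty$. We obtain
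$$E(z,\theta r)\le C_4(\theta^{1+\alpha}+\eta^\gamma)E+C_\theta r^2b,$$
with $C_4$ independent of $\theta$ and $\eta$. Choose $\theta$ with $2C_4\theta^{\alpha-\alpha_1}\le1$, and then $\eta$ with $\eta^\gamma\le\theta^{1+\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
\emph{Sufficiency.} By \eqref{P} and the maximal theorem, $\|\Phi\|_p\le C\|f\|_p$. For $j<\nu+3$ we have $E(z,r_j)\le C\|u\|_1\le C\inf_\Omega\Phi$. Iterating Lemma \ref{decay} therefore gives
$$r_k^{-2}E(z,r_k)\le C\sum_{j=0}^k2^{(k-j)(1-\alpha_1)}\inf_{A(z,r_j)}\Phi .$$
Let $x\in\Omega^k$ and let $z\in\pO$ be nearest to $x$, so that $B_{d(x)}(x)\subset\Omega_{r_k}(z)$. Apply (H3) to $u-a\ell_{z,r_k}$ and use \eqref{count}:
$$[D^2u]_{p;x,d(x)/4}\le C[f]_{p;x,d(x)/2}+C\sum_{j=0}^k2^{(k-j)(1-\alpha_1)}\big(P_j(\Phi^p)(x)\big)^{1/p}.$$
By \eqref{count}, the norm of the last sum in $L^p(\Omega^k)$ is at most
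$$C\sum_{j=0}^k2^{-(k-j)(\alpha_1-1+1/p)}\|\Phi\|_{L^p(\Sigma_j)}.$$
Since $\alpha_1>1-1/p$, Young's inequality for sequences bounds the $\ell^p$ norm in $k$ of this quantity by $C\|\Phi\|_p$. Finally, Fubini's theorem gives $\int_\Omega[\psi]^p_{p;x,\tau d(x)}\,dx\approx\|\psi\|_p^p$ for $\tau=1/4$ and $\tau=1/2$. This proves \eqref{W}.

\emph{Necessity.} Let $F=S$. By monotone convergence it suffices to prove \eqref{P} for bounded $f\ge0$. Solve $S[u]=-Mf$ with $u=0$ on $\pO$, and let $L'$ be a linearization at $G$. Then $L'u\le-Mf\le-c\|f\|_1$ and $L'G\ge-1$. Hence $u\ge c\|f\|_1G$.

Fix $z\in\pO$ and put $a(r)=\inf_{\Omega_r(z)}u/G$. Let $Nr\le\rho_0$. In $\Omega_{Nr}(z)$ we have $L'G=0$, and $v_2=u-a(Nr)G$ is nonnegative with $L'v_2\le-Mf$. Since $Mf\ge c[f]_{z,r}$ in $\Omega_r(z)$, comparison with a paraboloid in $2A(z,r)$ gives $v_2\ge cr^2[f]_{z,r}$ on $A(z,r)$. Lemma \ref{bhp} with $v_1=G$ then yields
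$$a(r)\ge a(Nr)+c\,r^2[f]_{z,r}/G_r(z).$$
Sum this over $r=r_j$ with $j\le k$ and $Nr_j\le\rho_0$, using that $a$ is monotone. For the finitely many other $j$, $T_jf(z)\le C\|f\|_1\le Ca(r_k)$. We get $\sum_{j\le k}T_jf(z)\le Ca(r_k)$.

Take $x\in\Omega^k$ with nearest boundary point $z$. Then \eqref{shift} gives $\cI f(x)\le Ca(r_k)\le Cu(x)/G(x)$. By Lemma \ref{rellich} and \eqref{W},
$$\|w\,\cI f\|_p\le C\|\beta u/d^2\|_p\le C\|Mf\|_p\le C\|f\|_p.\qedhere$$
\end{proof}

It remains to analyze \eqref{P}. From here on, only Lemma \ref{G} is used about the equation.

\begin{lemma}\label{equiv}
Property \eqref{P} is equivalent to each of the statements $(ii)$ and $(iii)$ of Theorem \ref{t1}. It implies \eqref{ball}.
\end{lemma}

\begin{proof}
Let (D) be the statement that $\mu(\Omega)<\infty$ and
\begin{equation}\label{D}
\Big\|\sum_{Q\in\cF(R)}t_Qm_Q^{-1/p}\chi_Q\Big\|_{L^p(\mu)}^p\le C\sum_{Q\in\cF(R)}t_Q^p\qquad(t_Q\ge0),
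\end{equation}
uniformly over cubes $R$ with $d_R\le1/2$. The dual form of \eqref{D} is
$$\sum_{Q\in\cF(R)}m_Q^{1-p'}\Big(\int_Q\psi\,d\mu\Big)^{p'}\le C\int\psi^{p'}d\mu\qquad(\psi\ge0).$$
Taking $\psi=\chi_R$ gives \eqref{test}. Conversely, \eqref{test} implies the dual form by the dyadic Carleson embedding theorem, which holds for any finite measure. So (D) is equivalent to $(iii)$. We now prove (D)$\Rightarrow$\eqref{P}$\Rightarrow(ii)\Rightarrow$(D).

\emph{{\rm(D)} implies \eqref{P}.}
There are finitely many dyadic grids such that every ball lies in a cube of comparable size from one of them. So there is a finite family $\mathcal R$ of cubes of diameter at most $1/2$ such that, with $f_Q$ the mean of $|f|$ on $Q$,
\begin{equation}\label{disc}
\cI f\le C\|f\|_1+C\sum_{R\in\mathcal R}\sum_{Q\in\cF(R)}d_Q^{n/p}f_Q\,m_Q^{-1/p}\chi_Q .
\end{equation}
We have $f_Q\le C\inf_{A_Q}Mf$, and the balls $A_Q$ have bounded overlap. Hence $\sum_Q d_Q^nf_Q^p\le C\|f\|_p^p$, and \eqref{P} follows.

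\emph{\eqref{P} implies $(ii)$.}
Put $f=h|D\phi|+G|\phi|$. Each $x\in\Omega$ is the vertex of a cone $\Gamma$ of fixed height and aperture on which $d(y)\ge c|x-y|$. On the half of $\Gamma$ far from $x$ we have $G\ge c$. Integration along rays therefore gives
$$|\phi(x)|\le C\|f\|_1+C\int_\Gamma\frac{|D\phi(y)|}{|x-y|^{n-1}}\,dy .$$
The region $|x-y|<d(x)/2$ contributes at most $Cd(x)Mf(x)/h(x)$. Where $y\in\Gamma$ and $d(x)/2\le|x-y|\approx r_j$, Lemma \ref{G}$(i)$ gives $h(y)\ge cG_{r_j}(x)/r_j$. So the rest contributes at most $C\cI f(x)$. Since $wd/h=\beta\le C$, we get $w|\phi|\le Cw\,\cI f+CMf$, and \eqref{hardy} follows.

\emph{$(ii)$ implies \eqref{ball} and {\rm(D)}.}
Taking $\phi=1$ shows that $\mu(\Omega)<\infty$. Let $z\in\pO$ and $r=r_i$. We first claim that, for $0<\delta<1$,
\begin{equation}\label{R1}
\int_{\Omega_r(z)}h^p\Big(\frac rd\Big)^{1/2}\le C_\delta r^nh_i(z)^p+C\delta^{p-1/2}r^p\mu(B_{2r}(z)).
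\end{equation}
Use Lemma \ref{G}$(iv)$ with $\epsilon=1/(4p)$, and put $\psi=(dw)^p\chi_{\Omega_{2r}(z)}$. Let $x\in\Omega_r(z)\cap\Omega^k$, with nearest boundary point $y$. If $k\le i$, then $h(x)\le Ch_i(z)$.

If $k>i$, let $j$ be the largest index in $(i,k]$ with $\beta(y,r_j)>\beta_0$, and let $j=i$ if there is none. Then $h(x)^p\le C2^{(k-j)/4}h_j(y)^p$. When $j=i$ we have $h_j(y)\le Ch_i(z)$. When $j>i$, \eqref{bw} and \eqref{count} give $h_j(y)^p\le CP_j\psi(x)$. In all cases,
$$h(x)^p\le C\big(r/d(x)\big)^{1/4}h_i(z)^p+C\sum_{i<j\le k}2^{(k-j)/4}P_j\psi(x).$$
Multiply by $(r/d)^{1/2}\approx2^{(k-i)/2}$, integrate, and sum over $k$. By \eqref{adr} and \eqref{count}, the left side of \eqref{R1} is at most
$$Cr^nh_i(z)^p+C\int_{\Omega_{2r}(z)}(r/d)^{1/2}(dw)^p .$$
On $\{d\ge\delta r\}$ we have $dw=\beta h\le C_\delta h_i(z)$. On $\{d<\delta r\}$ the integrand is at most $\delta^{p-1/2}r^pw^p$. This proves \eqref{R1}.

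Next, \eqref{hardy} with a cutoff function gives $r^p\mu(B_{r/2}(z))\le C\int_{\Omega_r(z)}h^p$. Put $\Theta(r)=r^{2p-n}\mu(B_r(z))/G_r(z)^p$. For a small fixed $\delta$, \eqref{R1} and doubling yield
$$\Theta(r/2)\le C+\tfrac12\Theta(2r).$$
Since $\Theta(1)+\Theta(2)\le C\mu(\Omega)$, the function $\Theta$ is bounded uniformly in $z$. This is \eqref{ball}. Inserting it into \eqref{R1}, we find
\begin{equation}\label{R2}
\int_{\Omega_r(z)}h^p(r/d)^{1/2}\le Cr^{n-p}G_r(z)^p\qquad(z\in\pO,\ 0<r\le1).
\end{equation}

Finally, let finitely many $t_Q$ be nonzero and put $\phi=\sum t_Qm_Q^{-1/p}\zeta_Q$. Here $\chi_Q\le\zeta_Q\le\chi_{2Q}$ and $|D\zeta_Q|\le C/d_Q$. A point $x\in\Omega$ lies in boundedly many cubes $2Q$ of each generation, and only in those with $d(x)\le2d_Q$. So H\"older's inequality gives
$$(|D\phi|+|\phi|)^p\le C\sum_Q(d_Q/d)^{1/2}d_Q^{-p}\,t_Q^pm_Q^{-1}\chi_{2Q}.$$
We have $G\le h$ and $2Q\subset B_{2d_Q}(z_Q)$. By \eqref{R2}, the $p$-th power of the right side of \eqref{hardy} is at most $C\sum t_Q^p$. This proves \eqref{D}.
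\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Take $F=S=L$. By Theorem \ref{t4} and Lemma \ref{equiv}, each of $(ii)$ and $(iii)$ is equivalent to \eqref{W}. Property \eqref{W} implies $(i)$ by density. Conversely, assume $(i)$. By Lemma \ref{unique}, $L:W^{2,p}\cap W^{1,p}_0\to L^p$ is bijective, so its inverse is bounded. By the same lemma, the inverse maps a bounded $f$ to $u_f$. This gives \eqref{W}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Part $(i)$ is contained in Lemma \ref{equiv}. For the other parts assume \eqref{ball}, so that $\mu(\Omega)<\infty$ and $\mu(Q)\le Cm_Q$.

$(ii)$ For $\psi\ge0$, H\"older's inequality gives
$$d_Q^{n/p}f_Q\,m_Q^{-1/p}\int_Qw\psi\le Cd_Q^{n/p}f_Q\|\psi\|_{L^{p'}(Q)}\le C\int_{A_Q}Mf\,M_{p'}\psi .$$
By \eqref{disc}, $\int_\Omega\psi w\,\cI f\le C\int_\Omega Mf\,M_{p'}\psi$. If $1<\tilde p<p$, then $\tilde p'>p'$, and the right side is at most $C\|f\|_{\tilde p}\|\psi\|_{\tilde p'}$. So \eqref{P} holds with exponent $\tilde p$.

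$(iii)$ Choose $\epsilon>0$ with $\tau=p-n-\epsilon p>0$, and take $\beta_0$ from Lemma \ref{G}$(iv)$. For $y\in\pO$ put $m_j(y)=r_j^{n-p}h_j(y)^p$. Then
\begin{equation}\label{grow}
m_k(y)\ge c2^{\tau(k-i)}m_i(y)\qquad\text{if }\beta(y,r_j)\le\beta_0\text{ for all }i<j<k .
\end{equation}
For $Q\in\cF(R)$ define $i=i(Q)$ by $d_Q\le r_i<2d_Q$. Call $Q$ \emph{rough} if $\beta(y,r_k)>\beta_0$ for some $y\in\bar Q\cap\pO$ and some $k>i$, and \emph{flat} otherwise.

If $P$ is flat and $Q\in\cF(P)$, then \eqref{grow} with $y=z_Q$ gives
$$m_Q\ge c(d_P/d_Q)^\tau m_P\ge c(d_P/d_Q)^\tau\mu(Q).$$
So the cubes of $\cF(P)$ contribute at most $C\mu(P)$ to the left side of \eqref{test}. Summing over the maximal flat cubes $P$, we see that all flat cubes together contribute at most $C\mu(R)$.

Let $Q$ be rough. Take $y$ as in the definition and the smallest corresponding $k$. By \eqref{grow}, \eqref{bw} and \eqref{ball},
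$$c2^{\tau(k-i)}m_i(y)\le m_k(y)\le C\mu(A(y,r_k))\le Cm_i(y).$$
Hence $k-i\le C$ and $m_Q\le C\mu(A(y,r_k))$. As $Q$ varies, these balls have bounded overlap. For every $P\in\cF(R)$ it follows that
$$\sum_{Q\in\cF(P)\text{ rough}}m_Q\le C\mu(B_{2d_P}(z_P))\le Cm_P .$$
Give each rough cube $Q$ the mass $m_Q$, and consider the map $\psi\mapsto\big(m_Q^{-1}\int_Q\psi\,d\mu\big)_Q$. It is bounded from $L^\infty(\mu)$ to $\ell^\infty$. By the last inequality, applied to the maximal cubes of a level set, it is also of weak type $(1,1)$. By interpolation it is of strong type $(p',p')$. Taking $\psi=\chi_R$ shows that the rough cubes also contribute at most $C\mu(R)$. Thus \eqref{test} holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
$(i)$ On a $C^{1,Dini}$ domain, the Hopf lemma and the boundary Lipschitz estimate hold for equations with measurable coefficients, by barriers built from the regularized distance \cite{Li}; see also \cite{Sa}. So $h\approx1$. By Poincar\'e's inequality, the right side of \eqref{hardy} is then comparable to $\|\phi\|_{W^{1,p}(\Omega)}$.

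$(ii)$ By H\"older's inequality, $\omega$ is a Dini modulus. We have $\beta\le C\omega(Cd)$ and $\int_{\Omega^k}|\phi|^p\le Cr_k\|\phi\|^p_{W^{1,p}(\Omega)}$. Sum over $k$ and use $(i)$.

$(iii)$ By Lemma \ref{geo}$(iii)$, the optimal hyperplane is uniformly transversal to the graph direction whenever $\beta(z,r)$ is small. So, up to fixed dilations of $r$, the number $r\beta(z,r)$ is comparable to the mean deviation of the graph function from affine functions at scale $r$. By the description of Besov spaces in \cite{Do}, $\pO\in W^{2-1/p,p}$ if and only if $\beta/d\in L^p(\Omega)$. In that case $\Omega$ is $C^{1,1-n/p}$, and $(i)$ applies because $W^{1,p}\subset L^\infty$.

Conversely, let $p$ be admissible, so that $w\in L^p$. Since $\Omega$ is $C^1$, $\beta(z,r)\to0$ uniformly as $r\to0$. Lemma \ref{G}$(iv)$ then gives $G_r(z)\ge c_\epsilon r^{1+\epsilon}$ for every $\epsilon>0$. By \eqref{bw}, $\beta(z,r)\le C_\epsilon r^{1-n/p-\epsilon}$. By Campanato's theorem, $\Omega$ is $C^{1,\delta}$ for some $\delta>0$. Hence $h\approx1$, and $\beta/d=w/h\in L^p$.
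\end{proof}

\section{Fully nonlinear elliptic equations}

Let $F(X,x)$ be uniformly elliptic with constants $\lambda,\Lambda$ and convex in $X$, with $F(0,x)=0$. Assume that
$$|F(X,x)-F(X,y)|\le\omega_F(|x-y|)\,|X|\qquad(x,y\in\mathbb R^n)$$
for a modulus of continuity $\omega_F$. The recession operator
$$S(X,x)=\lim_{t\to\infty}t^{-1}F(tX,x)$$
has the same properties and is positively homogeneous. By convexity, \eqref{FS} holds. Define $G$ by $S[G]=-\chi_{B^*}$ and $G=0$ on $\pO$.

Let $p_0=p_0(n,\lambda,\Lambda)\in[n/2,n)$ be Escauriaza's exponent \cite{E}. For $t>p_0$, the Aleksandrov estimate holds with the $L^t$ norm of the right-hand side. Moreover, $F$ and $S$ satisfy interior $W^{2,t}$ estimates \cite{C,E} and $W^{2,t}$ estimates up to a flat boundary \cite{W}.

\begin{thm}\label{t5}
Let $\Omega$ be a bounded Lipschitz domain and $p_0<p<\infty$. Each of the statements $(ii)$ and $(iii)$ of Theorem \ref{t1}, with this $G$, is equivalent to the following one. For all $f\in L^p(\Omega)$ and $g\in W^{2,p}(\Omega)$, the problem
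$$F(D^2u,x)=f\ \text{ in }\Omega,\qquad u=g\ \text{ on }\pO$$
has a solution $u\in W^{2,p}(\Omega)$, and
\begin{equation}\label{nl}
\|u\|_{W^{2,p}(\Omega)}\le C\big(\|f\|_{L^p(\Omega)}+\|g\|_{W^{2,p}(\Omega)}\big).
\end{equation}
Theorem \ref{t2} and Corollary \ref{c3} hold for this problem, for exponents greater than $p_0$.
\end{thm}

\begin{proof}
We check (H1)--(H4) for the pairs $(F,S)$ and $(S,S)$, with $p_0<q<p$. On a Lipschitz domain the Dirichlet problem has an $L^t$-viscosity solution \cite{CKLS}. By interior regularity it is a strong solution \cite{CCKS}, which gives (H1). The Aleksandrov estimate in $L^q$ gives (H2). Combined with the local maximum principle and the interior estimate, it also gives (H3). The flat boundary estimate with large $t$ gives (H4).

Assume $(ii)$ or $(iii)$. By Lemma \ref{equiv} and Theorem \ref{t4}, \eqref{W} holds for $F$. Let $f$ be bounded, let $g$ be smooth, and let $u$ be given by (H1). Then $|F[u-g]|\le|f|+C|D^2g|$, so \eqref{nl} holds. For general data we approximate. The solutions are bounded in $W^{2,p}(\Omega)$, and they converge uniformly by the Aleksandrov estimate. The limit is a strong solution by the stability theorem of \cite{CCKS}.

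Conversely, assume solvability with \eqref{nl}. Solutions in $W^{2,p}$ are unique by the Aleksandrov estimate, so \eqref{W} holds for $F$. By scaling, it holds with the same constant for $F_t(X,x)=t^{-1}F(tX,x)$. Let $f$ be bounded, and let $F_t[v_t]=f=S[v]$ with zero boundary values. The $v_t$ are bounded in $W^{2,p}(\Omega)$, hence equicontinuous on $\bar\Omega$. By dominated convergence, $F_t[v]\to f$ in $L^n_{loc}(\Omega)$ as $t\to\infty$. The Aleksandrov estimate on $\{d>\delta\}$, with $\delta$ arbitrarily small, shows that $v_t\to v$ uniformly. Thus \eqref{W} holds for $S$. Theorem \ref{t4} for the pair $(S,S)$ gives \eqref{P}, and Lemma \ref{equiv} gives $(ii)$ and $(iii)$.

The proofs of Theorem \ref{t2} and Corollary \ref{c3} use only Lemma \ref{G} and the fact that $G$ solves a linear equation with measurable coefficients. They apply unchanged.
\end{proof}

\begin{re}
In particular, on a $C^{1,\alpha}$ domain with $\alpha>1-1/p$, convex equations satisfy the full $W^{2,p}$ estimate for every $p>p_0$. Concave equations reduce to this case by changing the sign of $u$. By comparison, \cite[Theorem 5.1]{LLZ} assumes interior $W^{2,p}$ and pointwise boundary $C^{1,\alpha_0}$ estimates in place of convexity. For general $f\in L^p$ with $p>n$, one has $\alpha_0\le1-n/p$, and that theorem yields $D^2u\in L^t$ only for $t<p/n$.
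\end{re}

\end{document}
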